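\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{geometry}

\title[Calabi--Yau varieties and non-big divisors]{Birational boundedness of Calabi--Yau varieties and the topology of non-big divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\tH}{\widetilde{H}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
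\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
The collections of prime divisors on a variety whose sum is not big form a simplicial complex. We prove that $n$-dimensional Calabi--Yau varieties with stable tangent sheaf are bounded modulo flops as soon as a finite induced subcomplex has homology in some degree at least $n-1$. No fibration or polarization is assumed. Under the cone conjecture, it follows that outside a bounded set the group of pseudo-automorphisms has virtual cohomological dimension at least $\rho-n$.
\end{abstract}
\maketitle

\section{Introduction}
All varieties are defined over $\bC$, and $n\geq 2$ is an integer.

Boundedness is now understood fairly well for log Calabi--Yau pairs with many rational curves. Han and Jiang \cite{HJ22} showed that rationally connected klt log Calabi--Yau pairs of fixed index are bounded modulo flops, and Birkar \cite[Theorems~1.6 and 1.7]{Bir23b} removed the condition on the index. One motivation for these results is the following problem, usually attributed to Yau.

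\begin{conj}\label{conj}
Projective manifolds of a fixed dimension $n\geq 3$ with holonomy $\mathrm{SU}(n)$ form a bounded family.
\end{conj}

Most of what is known about Conjecture~\ref{conj} concerns varieties with a fibration, to whose base the rationally connected case applies; see \cite{BDCS24, FHS25, EFGMS25}. Without a fibration there are bounds for discrete invariants, such as the index and the rank of the transcendental Hodge structure \cite{OAI26, HLS26}; for Picard numbers see \cite{Xu26}. Such bounds do not produce a polarization of bounded degree, as K3 surfaces show. For K3 surfaces, on the other hand, a polarization can be extracted from the shape of the cone of curves: by Nikulin's theorem, only finitely many Picard lattices of rank at least $3$ give a finite automorphism group \cite{Nik83, Nik84}. The proof uses hyperbolic geometry.

In this paper we obtain a bounded polarization from the shape of the effective cone in every dimension, whether or not this cone is polyhedral. A \emph{Calabi--Yau variety} will be a $\bQ$-factorial projective variety $X$ with canonical singularities and $K_X\sim_\bQ 0$. We call it \emph{stable} if its tangent sheaf is slope stable. This covers the manifolds in Conjecture~\ref{conj}, projective hyperk\"ahler manifolds, and their singular analogues (see \S\ref{sec: CY}). The simplest form of our result is of Helly type.

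\begin{thm}\label{thm helly}
Fix $n$. The varieties $X$ such that
\begin{enumerate}
\item $X$ is a stable Calabi--Yau variety of dimension $n$, and
\item $X$ carries $n+1$ effective divisors whose sum is big, while no $n$ of them have big sum,
\end{enumerate}
are bounded modulo flops.
\end{thm}

Nothing is assumed about the degrees, singularities or intersection numbers of these divisors. To state the general form, let $\cA$ be a finite set of prime divisors on $X$. Denote by $\cN(\cA)$ the simplicial complex of all subsets of $\cA$ whose sum is not big.

\begin{thm}\label{thm main}
Fix $n$. The varieties $X$ such that
\begin{enumerate}
\item $X$ is a stable Calabi--Yau variety of dimension $n$, and
\item $\tH_i(\cN(\cA),\bZ)\neq 0$ for some finite set $\cA$ of prime divisors on $X$ and some $i\geq n-1$,
\end{enumerate}
are bounded modulo flops. Each of them carries a big Weil divisor whose volume is at most an explicit constant depending only on $n$.
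\end{thm}

Let $\mathcal{P}_n$ be the set of varieties in Theorem~\ref{thm main}. For a stable Calabi--Yau variety outside $\mathcal{P}_n$, finitely many divisors can cover only a topologically small part of the boundary of the pseudo-effective cone.

\begin{cor}\label{cor boundary}
Let $X\notin\mathcal{P}_n$ be a stable Calabi--Yau variety of dimension $n$ and Picard number $\rho$, and let $\cA$ be a finite set of prime divisors on $X$. Let $W$ be the set of boundary rays of the pseudo-effective cone which are not in the cone spanned by $\cA$. Then $\tH_k(W,\bQ)=0$ for $-1\leq k\leq \rho-n-2$. In particular, $W$ is non-empty if $\rho\geq n+1$ and connected if $\rho\geq n+2$.
\end{cor}

For $n=2$, the non-emptiness is a form of Nikulin's theorem. The higher homology is related to infinite groups of birational symmetries. Let $\Gamma_X\subset \mathrm{GL}(N^1(X))$ be the image of the group of small birational self-maps of $X$.

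\begin{thm}\label{thm group}
Fix $n$. The varieties $X$ such that
\begin{enumerate}
\item $X$ is a stable Calabi--Yau variety of dimension $n$,
\item the big cone of $X$ is covered by the $\Gamma_X$-translates of a cone spanned by finitely many effective divisors, and
\item $H^k(\Gamma_X,\bZ\Gamma_X)\neq 0$ for some $k<\rho(X)-n$,
\end{enumerate}
belong to $\mathcal{P}_n$, and hence are bounded modulo flops. Given \textup{(2)}, condition \textup{(3)} holds if $\operatorname{vcd}\Gamma_X<\rho(X)-n$, or if $\rho(X)\geq n+2$ and $\Gamma_X$ is not one-ended.
\end{thm}

Condition (2) is predicted by the Morrison--Kawamata cone conjecture; see \cite{GLSW24}. Granting it, an unbounded set of stable Calabi--Yau varieties with $\rho\geq n+2$ can only consist, up to a bounded subset, of varieties with large one-ended groups. For example, groups which are virtually free, virtually a non-trivial free product, or virtually abelian of rank less than $\rho-n$, all force boundedness.

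We do not prove Conjecture~\ref{conj}. Our hypotheses are never satisfied when $\rho\leq n$, and our conclusion is only modulo flops. A restriction of this kind is unavoidable for a method that applies to K3 surfaces; see Remark~\ref{rem sharp}.

The proof has three steps. First, we show that a big divisor with bounded Seshadri constant at a very general point dominates a big Weil divisor of bounded volume. For this we apply Kempf's instability theory to a tensor built from the jets of a linear system. Second, a Wronskian computation shows that every reduced divisor satisfies Siu's bigness inequality as if it were movable, provided that Seshadri constants are large. Third, this inequality makes divisors behave like vectors in an $n$-dimensional space, and a greedy algorithm then kills the homology of $\cN(\cA)$ in degrees at least $n-1$.

Several of the ideas have precedents. The first step combines the differentiation argument of \cite{EKL95} with the treatment of unstable tensors in \cite{Bog79, RR84}. It replaces the known fact that a small Seshadri constant on a Calabi--Yau variety produces a fibration \cite{OAI26}, \cite[Lemma~3.2]{HLS26}. Determinants of jets also play a central role in the recent work on non-vanishing surveyed in \cite{Sur26}. The third step is modelled on Nikulin's choice of a farthest wall and on Wegner's collapsing of nerves of convex sets \cite{Weg75}. The closest statement to Theorem~\ref{thm helly} that we know is in \cite[\S 2]{Xu26}: on a Calabi--Yau threefold of large Picard number whose non-zero movable classes are all big, a minimal set of prime divisors with big sum has at most ten elements.

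\begin{ques}
Does Theorem~\ref{thm main} remain true with $i\geq 1$ in place of $i\geq n-1$?
\end{ques}

\section{Preliminaries}

In this section $X$ is a $\bQ$-factorial normal projective variety of dimension $n$. An open subset is \emph{large} if its complement has codimension at least two.

\subsection{Divisors and volumes}
For real classes we write $L\preceq L'$ if $L'-L$ is pseudo-effective. The classes of Weil divisors form a lattice in $N^1(X)$. Whether an effective $\mathbb{R}$-divisor is big depends only on its support.

For a big class $L$, let $N_\sigma(L)=\sum_E\sigma_E(L)E$ be the negative part of its divisorial Zariski decomposition \cite[Chapter~III]{Nak04}. The class $L-N_\sigma(L)$ lies in the closed movable cone. The functions $\sigma_E$ are continuous on the big cone, and $\sigma_E(L+D)\leq\sigma_E(L)+\operatorname{mult}_E D$ for every effective divisor $D$.

\begin{lem}\label{lem siu}
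If $L$ is big and $P$ lies in the closed movable cone, then
\[
P\preceq \frac{\vol(L+P)}{\vol(L)}\,L.
\]
\end{lem}
\begin{proof}
By continuity we may assume that $L$ and $P$ are $\bQ$-divisors and that a multiple of $P$ has no fixed component. By Fujita approximation \cite[Theorem~11.4.4]{Laz04}, there are a resolution $\mu\colon Y\to X$ and nef $\bQ$-divisors $A\preceq\mu^*L$ and $M\preceq \mu^*P$ such that $\mu_*M\equiv P$ and $A^n$ is arbitrarily close to $\vol(L)$. Siu's inequality \cite[Theorem~2.2.15]{Laz04} gives $M\preceq (nA^{n-1}\cdot M/A^n)A$. Also $nA^{n-1}\cdot M\leq (A+M)^n\leq\vol(L+P)$. Now push forward to $X$.
\end{proof}

\subsection{Seshadri constants and initial forms}\label{sec: seshadri}
For a big class $L$, let $\eps(L)>0$ be the moving Seshadri constant of its pullback at a very general point of a resolution. We use the following facts from \cite[\S 6]{ELMNP09}.
\begin{enumerate}
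\item[(E1)] The function $\eps$ is continuous, homogeneous of degree one and superadditive on the big cone. Hence $L\preceq L'$ implies $\eps(L)\leq\eps(L')$.
\item[(E2)] If $L$ is a $\bQ$-divisor, then $\eps(L)$ is the supremum of $k/m$ over all $(m,k)$ such that $mL$ is Cartier and its sections separate $k$-jets at a general point.
\end{enumerate}

Let $mL$ be Cartier, $V=H^0(X,mL)$, and $x\in X$ a smooth point. Taking the terms of degree $j$ of the sections vanishing to order at least $j$ at $x$ gives a subspace
\[
V_j(x)\subset \Sym^j(\mathfrak{m}_x/\mathfrak{m}_x^2).
\]
We view it as a linear system on the projective space of tangent directions at $x$.
\begin{enumerate}
\item[(E3)] If $x$ is very general and $i>m\eps(L)$, then the forms in $V_i(x)$ have a common zero.
\end{enumerate}
Indeed, otherwise $x$ is an isolated base point of the sections vanishing to order $i$ at $x$. After resolving the rest of their base locus, we obtain a nef divisor with Seshadri constant at least $i$ at $x$, which differs from the pullback of $mL$ by an effective divisor missing $x$. This gives $\eps(L)\geq i/m$.

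\subsection{Calabi--Yau varieties}\label{sec: CY}
Write $\Omega$ for the reflexive cotangent sheaf of $X$.

\begin{defn}
A Calabi--Yau variety $X$ is \emph{stable} if there is an ample divisor $A$ such that $c_1(\Omega/\cG)\cdot A^{n-1}>0$ for every saturated subsheaf $0\neq\cG\subsetneq\Omega$.
\end{defn}

Projective manifolds with holonomy $\mathrm{SU}(n)$ or $\mathrm{Sp}(n/2)$ are stable. So are $\bQ$-factorial irreducible Calabi--Yau and irreducible symplectic varieties \cite{GGK19}.

Let $X$ be any Calabi--Yau variety. A resolution of $X$ has pseudo-effective canonical divisor, so every torsion-free quotient of its cotangent bundle has pseudo-effective determinant \cite{CP19}. Therefore
\begin{equation}\label{eq CP}
c_1(\Omega/\cG)\succeq 0\quad\text{for every saturated subsheaf }\cG\subset\Omega.
\end{equation}

If $L$ is a big $\bQ$-divisor on $X$, then $(X,\Delta)$ is klt for some effective $\Delta\sim_\bQ tL$ with $t>0$. By \cite{BCHM10} we can run an $L$-MMP which ends with a model on which $L$ is nef. It contracts every component of $N_\sigma(L)$, and all of its models are Calabi--Yau varieties.

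\subsection{Unstable tensors}
Let $\mathsf{S}$ be a homogeneous polynomial representation of $\mathrm{GL}_n$, regarded as a functor on vector bundles of rank $n$. Assigning weights $\lambda=(\lambda_1,\dots,\lambda_n)$ to a basis of a vector space $U$ defines a grading of $\mathsf{S}(U)$. We write $|\lambda|$ for the Euclidean norm.

\begin{lem}\label{lem kempf}
Let $X$ be a Calabi--Yau variety, $M$ a Cartier divisor, and $w$ a non-zero section of $\mathsf{S}(\Omega)\otimes\cO(M)$ over a large open subset of the smooth locus. Suppose that, at the geometric generic point of $X$, there are a basis of $\Omega$ and integral weights $\lambda\neq 0$ with sum zero such that every graded component of $w$ has weight at least $\mu>0$. Then there is a saturated subsheaf $0\neq\cG\subsetneq\Omega$ with
\[
\frac{\mu}{n^2|\lambda|}\,c_1(\Omega/\cG)\preceq M.
\]
\end{lem}
\begin{proof}
This is the argument of \cite{RR84}. By Kempf's theorem \cite[Theorem~4.2]{Kem78}, the ratio of the lowest weight of $w$ to the norm is maximized by a one-parameter subgroup $a$ of $\mathrm{SL}_n$ defined over $\bC(X)$. Let $a_1>\dots>a_s$ be its distinct weights on $\Omega$, and let $\mu_0$ be the lowest weight of $w$. Thus $\mu_0/|a|\geq\mu/|\lambda|$. The weight filtration extends to saturated subsheaves
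\[
0=\cG_0\subset\cG_1\subset\dots\subset\cG_s=\Omega,
\]
where $\mathrm{gr}_l=\cG_l/\cG_{l-1}$ has weight $a_l$. They are subbundles over a large open set. There $w$ has a lowest component $w_0$, which is a section of the weight $\mu_0$ part of $\mathsf{S}(\bigoplus\mathrm{gr}_l)\otimes\cO(M)$.

By the Kirwan--Ness criterion (\cite[Theorem~9.3]{Nes84}, \cite[\S 12]{Kir84}, \cite[Proposition~1.12]{RR84}), optimality of $a$ implies that $w_0$ is semistable for the subgroup generated by $\prod\mathrm{SL}(\mathrm{gr}_l)$ and the central subtorus of $\mathrm{SL}_n\cap\prod\mathrm{GL}(\mathrm{gr}_l)$ orthogonal to $a$. So some homogeneous invariant $Q$ of this subgroup, of degree $e>0$, does not vanish at $w_0$ generically.

The polynomial $Q$ is a semi-invariant of $\prod\mathrm{GL}(\mathrm{gr}_l)$, with a character $\prod\det(\mathrm{gr}_l)^{b_l}$. Orthogonality gives $b_l=\alpha a_l+\beta$ for constants $\alpha,\beta$, and evaluating on $a$ gives $\alpha|a|^2=e\mu_0$. Hence $Q(w_0)$ is a non-zero section of $eM+\sum b_lc_1(\mathrm{gr}_l)$. Since $K_X\equiv0$, summation by parts yields
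\[
\frac{\mu_0}{|a|^2}\sum_{l<s}(a_l-a_{l+1})\,c_1(\Omega/\cG_l)\preceq M.
\]
All summands are pseudo-effective by \eqref{eq CP}. As $|a|\leq\sqrt n\,(a_1-a_s)$, some difference $a_l-a_{l+1}$ is at least $|a|/n^2$. Take $\cG=\cG_l$.
\end{proof}

\subsection{Boundedness}
As in \cite{HJ22}, a set of Calabi--Yau varieties is \emph{bounded modulo flops} if each member is isomorphic in codimension one to a fiber of one fixed projective morphism between schemes of finite type.

\begin{lem}\label{lem bdd}
Fix $n$ and $v$. The $n$-dimensional Calabi--Yau varieties carrying a big Weil divisor of volume at most $v$ are bounded modulo flops.
\end{lem}
\begin{proof}
Run an MMP $X\dashrightarrow X'$ for the given divisor. Then $X'$ is a klt Calabi--Yau variety with a nef and big Weil divisor of volume at most $v$. Such varieties form a bounded family by \cite[Corollary~1.6]{Bir23a}.

The divisors contracted by $X\dashrightarrow X'$ have log discrepancy $1$ over $X'$. By \cite[Corollary~1.4.3]{BCHM10} there is a crepant morphism $X''\to X'$ extracting exactly these divisors, so $X''$ is isomorphic to $X$ in codimension one. The variety $X''$ is canonical, has $K_{X''}\equiv 0$, and is of Fano type over the bounded base $X'$. Hence it is bounded by Birkar's theorem on Fano type fibrations; see \cite[Theorem~3.1 and Lemma~3.7]{HJ22}.
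\end{proof}

\section{Proofs of main theorems}

From now on $X$ is a Calabi--Yau variety of dimension $n$. We fix the constants
\begin{gather*}
C_1=4(n+1)(n+2)^{n-1},\qquad C_2=2^{n+1}+1,\qquad C_3=\big((2n+1)C_2\big)^{n-1},\\
C_4=3^nC_2^2C_3,\qquad R=2nC_4,\qquad \Lambda=2C_1R.
\end{gather*}

\subsection{Descending big divisors}
This is the only place where stability is used.

\begin{lem}\label{lem thin}
Assume that $X$ is stable. Let $L$ be a big $\bQ$-divisor and $v=\vol(L)^{1/n}$. If $v>6n\,\eps(L)$, then there is a pseudo-effective Weil divisor $N\not\equiv 0$ with $N\preceq (6n^3/v)L$.
\end{lem}
\begin{proof}
Take $m$ large and divisible, and put $V=H^0(X,mL)$ and $h=\dim V$. On the smooth locus, let $\cV^j$ be the kernel of the map from $V\otimes\cO$ to the bundle of $(j-1)$-jets of $mL$, with $\cV^0=V\otimes\cO$. There are injections
\[
\cV^j/\cV^{j+1}\hookrightarrow\Sym^j\Omega\otimes\cO(mL).
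\]
At a general point $x$ the image is $V_j(x)$; let $r_j$ be its dimension. The sheaves $\cV^j/\cV^{j+1}$ are locally free on a large open set, and the product of their determinants is trivial. So we obtain a non-zero section $w$ of
\[
\mathsf{S}(\Omega)\otimes\cO(hmL),\qquad \mathsf{S}(\Omega)=\bigotimes_j\bigwedge\nolimits^{r_j}\Sym^j\Omega .
\]

Put $d=\sum jr_j$. The number of monomials of degree at most $0.7\,mv$ is asymptotic to $(0.7)^nh$, which is less than $h/2$. As $\sum r_j=h$, we get $d\geq hmv/3$.

Next we bound the weights of $w$. At a general point, the partial derivatives of a form in $V_j(x)$ lie in $V_{j-1}(x)$. To see this, write a local section of $\cV^j$ in coordinates as
\[
\sum_b c_b(x)s_b(y)=g_x(y-x)+O(|y-x|^{j+1}),\qquad s_b\in V,
\]
with $g_x$ homogeneous of degree $j$, and differentiate with respect to $x$.

Let $i=\lfloor m\eps(L)\rfloor+1$. By (E3), at the geometric generic point we can choose a basis $z_1,\dots,z_n$ of $\Omega$ such that all forms in $V_i$ vanish at $[1:0:\dots:0]$. Then every form in every $V_j$ has degree less than $i$ in $z_1$. Otherwise one of its iterated derivatives would be a form in $V_i$ containing the monomial $z_1^i$.

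Give $z_1$ the weight $1-n$ and the other $z_l$ the weight $1$, so that $|\lambda|<n$. Each monomial occurring in $V_j$ has weight at least $j-nm\eps(L)$. Thus each component of $w$ has weight at least
\[
d-nhm\,\eps(L)\geq hmv/6.
\]
Lemma~\ref{lem kempf} now gives $\cG$ such that $N=c_1(\Omega/\cG)$ satisfies $(hmv/6n^3)N\preceq hmL$. This divisor is pseudo-effective by \eqref{eq CP} and numerically non-zero by stability.
\end{proof}

\begin{prop}\label{prop descent}
Assume that $X$ is stable and carries a big Weil divisor $H$ with $\eps(H)<\Lambda$. Then $X$ carries a big Weil divisor of volume at most $(6n\Lambda)^n$.
\end{prop}
\begin{proof}
The classes $H'$ with $0\preceq H'\preceq H$ form a compact set, so only finitely many of them are classes of big Weil divisors. Choose one, $H_0$, which is minimal for $\preceq$. Then $\eps(H_0)<\Lambda$ by (E1).

Suppose that $v=\vol(H_0)^{1/n}>6n\Lambda$. Since $\Lambda\geq n^2$, we have $6n^3/v<1$. For the divisor $N$ given by Lemma~\ref{lem thin}, the Weil divisor $H_0-N$ is therefore big. This contradicts minimality.
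\end{proof}

\subsection{Fixed components}
The next lemma says that the components of the negative part are small when the Seshadri constant is large.

\begin{lem}\label{lem wall}
Let $L$ be a big class on $X$. Then
\[
\sum_{\sigma_E(L)>0}E\ \preceq\ \frac{C_1}{\eps(L)}\,L .
\]
\end{lem}
\begin{proof}
By continuity of $\sigma_E$ and $\eps$, we may assume that $L$ is a $\bQ$-divisor. By (E2), choose $m$ and $k\geq m\eps(L)/2$ such that $V=H^0(X,mL)$ separates $k$-jets at a general point. Passing to multiples, we may take $k$ as large as we wish.

Put $r=\binom{k+n}{n}$, and choose an $r$-dimensional subspace $U\subset V$ mapping isomorphically onto the $k$-jets at a general point. The determinant of the jet map is a non-zero section $W$ of
\[
rmL+\frac{rk}{n+1}K_X
\]
over the smooth locus. Locally it is the Wronskian $\det(\partial^\alpha s_b)_{|\alpha|\leq k}$ of a basis of $U$. Its divisor is numerically equivalent to $rmL$. So it suffices to prove that
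\begin{equation}\label{eq wronskian}
\ord_E W\geq \frac{c\,rk}{2(n+1)},\qquad c=(n+2)^{1-n},
\end{equation}
for every prime divisor $E$ with $\sigma_E(L)>0$.

Some step $\pi\colon Y\to Y'$ of an $L$-MMP contracts $E$. Here $K_Y\equiv 0$, and $-L_Y$ is $\pi$-ample, where $L_Y$ is the strict transform of $L$. Let $z\in E$ be a general point. Then $X$ and $Y$ are smooth and isomorphic near $z$, we have $\ord_zW=\ord_EW$, and the fiber of $\pi$ has positive dimension at $z$.

\medskip

{\bf Step 1.} For $j>n+1$, there is a tangent direction at which all forms in $V_j(z)$ have multiplicity at least $j/(n+1)$.

Suppose not. Let $\mathfrak{b}$ be the base ideal, near $z$, of the sections in $V$ vanishing to order at least $j$ at $z$. On the blow-up of $z$, the weak transform of $\mathfrak{b}$ has multiplicity less than $j/(n+1)$ at every point of the exceptional divisor. By semicontinuity, $\mathfrak{b}$ has multiplicity less than $j/(n+1)$ on a punctured neighborhood of $z$.

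Let $D$ be the divisor on $Y$ of a general such section, and put $\Delta=\frac{n+1}{j}D$. By \cite[Propositions~9.2.26, 9.5.13 and 9.3.2]{Laz04}, the multiplier ideal $\cJ=\cJ(Y,\Delta)$ is trivial on a punctured neighborhood of $z$ and is contained in $\mathfrak{m}_z^2$. As $-(K_Y+\Delta)$ is $\pi$-ample, Nadel vanishing gives $R^1\pi_*\cJ=0$ \cite[Theorem~3.2]{Fuj11}. Hence $\cO_{Y'}\to\pi_*(\cO_Y/\cJ)$ is surjective. Since $z$ is an isolated point of the support of $\cO_Y/\cJ$, the local ring of $Y'$ at $\pi(z)$ surjects onto $\cO_{Y,z}/\mathfrak{m}_z^2$. So $\pi$ is unramified at $z$, a contradiction.

\medskip

{\bf Step 2.} We prove \eqref{eq wronskian}.

Put $u=\lceil j/(n+1)\rceil$. Having multiplicity at least $u$ at a point of $\mathbb{P}^{n-1}$ imposes $\binom{u+n-2}{n-1}\geq c\binom{j+n-1}{n-1}$ independent conditions on forms of degree $j$. By Step~1,
\[
\dim V_j(z)\leq (1-c)\binom{j+n-1}{n-1}\qquad\text{for } j>n+1 .
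\]
Choose a basis of $U$ with linearly independent initial forms at $z$, of orders $o_1,\dots,o_r$. For every $t\geq0$,
\[
\#\{b\mid o_b\leq t\}\leq(1-c)\binom{t+n}{n}+\binom{2n+1}{n}.
\]
On the other hand, $\sum_{|\alpha|\leq k}|\alpha|=\sum_{t=0}^{k-1}\big(r-\binom{t+n}{n}\big)$. Expanding the Wronskian, we get
\begin{align*}
\ord_zW&\geq\sum_b o_b-\sum_{|\alpha|\leq k}|\alpha|
\geq\sum_{t=0}^{k-1}\left(c\binom{t+n}{n}-\binom{2n+1}{n}\right)\\
&=\frac{c\,rk}{n+1}-k\binom{2n+1}{n}.
\end{align*}
For large $k$ this implies \eqref{eq wronskian}.
\end{proof}

We can now extend Lemma~\ref{lem siu} from movable classes to arbitrary reduced divisors.

\begin{prop}\label{prop siu}
Let $L$ be a big class and $D$ a reduced effective divisor on $X$, with $\eps(L+D)\geq 2C_1$. Then
\[
D\preceq C_2\,\frac{\vol(L+D)}{\vol(L)}\,L.
\]
\end{prop}
\begin{proof}
Put $N=N_\sigma(L+D)$ and $P=L+D-N$. Write $D=D'+D''$, where $D'$ is the sum of the components of $D$ contained in $\Supp N$. By Lemma~\ref{lem wall}, $D'\preceq\frac12(L+D)$.

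Comparing coefficients gives $N\leq N_\sigma(L)+D'$, so
\[
P\succeq (L-N_\sigma(L))+D''\succeq D''.
\]
Therefore $D\preceq P+\frac12(L+D)$, that is, $D\preceq 2P+L$. Finally, $\vol(L+P)\leq\vol(2L+D)\leq 2^n\vol(L+D)$. Apply Lemma~\ref{lem siu} to $P$, and use $\vol(L+D)\geq\vol(L)$.
\end{proof}

\subsection{Greedy sequences}
Fix an ample divisor $A$ on $X$. For effective divisors $D$ and $F$, put
\[
\tau(D,F)=\min\{s\geq0\mid D\preceq sA+RF\}.
\]
One may think of $\tau(D,F)$ as the length of $D$ modulo $F$.

\begin{defn}
Let $D_1,\dots,D_j$ be divisors and $\cB$ a finite set of further divisors, all effective. Put $F_l=D_1+\dots+D_l$ and $F_0=0$. The sequence $D_1,\dots,D_j$ is \emph{greedy for $\cB$} if
\[
\tau(D,F_{l-1})\leq\tau(D_l,F_{l-1})
\]
for all $1\leq l\leq j$ and all $D\in\{D_l,\dots,D_j\}\cup\cB$.
\end{defn}

The following lemma is the analogue of a fact of linear algebra. Suppose that $n-1$ vectors are chosen greedily from a set in an $n$-dimensional Euclidean space, and no further vector of the set completes them to a basis. Then the set does not span.

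\begin{lem}\label{lem key}
Let $D_1,\dots,D_{n-1},D_1',\dots,D_q'$, with $1\leq q\leq n$, be non-zero reduced effective divisors, pairwise without common components. Put $F=F_{n-1}$ and $H=F+D_1'+\dots+D_q'$. Assume that
\begin{enumerate}
\item $D_1,\dots,D_{n-1}$ is greedy for $\{D_1',\dots,D_q'\}$,
\item $F+D_i'$ is not big for any $i$, and
\item $H$ is big.
\end{enumerate}
Then $\eps(H)<\Lambda$.
\end{lem}
\begin{proof}
Suppose that $\eps(H)\geq\Lambda$. Put $t=1/R$ and $L_j=tH+F_j$. Every class $L\succeq tH$ has $\eps(L)\geq 2C_1$, so Proposition~\ref{prop siu} applies each time we use it below.

\medskip

{\bf Step 1.} We show that $\vol(L_{n-1})\geq t\vol(H)/C_3$.

Fix $1\leq j\leq n-1$, and put $s=\tau(D_j,F_{j-1})$. The divisor $H-F_{j-1}$ is a sum of at most $2n-1$ of the given divisors. By (1), each of them is $\preceq sA+RF_{j-1}$. Hence
\[
RL_{j-1}=H+RF_{j-1}\preceq(2n-1)sA+(2n+1)RF_{j-1}.
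\]
Since $H$ is big and $F_{j-1}$ is not, $s>0$. By the minimality of $s$, it follows that
\[
D_j\not\preceq\frac{R}{2n+1}L_{j-1}.
\]
Proposition~\ref{prop siu}, applied to $L_{j-1}$ and $D_j$, now gives
\[
\vol(L_j)\geq\frac{\vol(L_{j-1})}{(2n+1)C_2\,t}.
\]
Multiply these $n-1$ inequalities and use $\vol(L_0)=t^n\vol(H)$.

\medskip

{\bf Step 2.} We show that $L'=L_{n-1}+D_i'$ satisfies $\vol(L')\leq 3^nC_2\,t\vol(H)$.

We have $L'+H\preceq 3H$. So Proposition~\ref{prop siu}, applied to $L'$ and the reduced divisor $H$, gives
\[
H\preceq aL'=atH+a(F+D_i'),\qquad a=3^nC_2\frac{\vol(H)}{\vol(L')}.
\]
As $F+D_i'$ is not big, $at\geq1$. This is the required bound.

\medskip

{\bf Step 3.} Apply Proposition~\ref{prop siu} to $L_{n-1}$ and $D_i'$. By the first two steps, $D_i'\preceq C_4L_{n-1}$. Summing over $i$, we get
\[
H\preceq F+nC_4(tH+F)=\tfrac12H+(1+nC_4)F.
\]
Thus $F$ is big, which contradicts (2).
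\end{proof}

\begin{prop}\label{prop leray}
Assume that $\eps(H)\geq\Lambda$ for every big reduced effective divisor $H$ on $X$. Let $\cA$ be a finite set of prime divisors on $X$.
\begin{enumerate}
\item If the sum of $\cA$ is big, then some subset of $\cA$ with at most $n$ elements has big sum.
\item $\tH_i(\cN(\cA),\bZ)=0$ for all $i\geq n-1$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Suppose that a minimal subset with big sum has more than $n$ elements. Divide it into $n+1$ non-empty blocks and take the sum of each block. From these $n+1$ divisors choose $D_1,\dots,D_{n-1}$ successively, with $D_l$ maximizing $\tau(\,\cdot\,,F_{l-1})$ among those not yet chosen. Call the remaining two $D_1'$ and $D_2'$. By minimality, Lemma~\ref{lem key} applies, and its conclusion contradicts our assumption.

(2) Let $0\leq j\leq n-1$, let $D_1,\dots,D_j\in\cA$ be distinct, and let $\cB\subset\cA\setminus\{D_1,\dots,D_j\}$. Call these data \emph{admissible} if the sequence is greedy for $\cB$, the divisor $F_j$ is not big, and $F_j+D$ is not big for any $D\in\cB$. Consider the complex
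\[
\cN(F_j,\cB)=\Big\{S\subset\cB\ \Big|\ F_j+\sum_{D\in S}D\text{ is not big}\Big\}.
\]
We claim that for admissible data
\begin{equation}\label{eq claim}
\tH_i(\cN(F_j,\cB),\bZ)=0\qquad\text{for } i\geq n-1-j.
\end{equation}
Assertion (2) is the case where $j=0$ and $\cB$ is the set of non-big members of $\cA$. We argue by descending induction on $j$, and for fixed $j$ by induction on $|\cB|$. The claim is clear if $\cB=\emptyset$.

\medskip

{\bf Case 1.} $j=n-1$.

Suppose that $F_{n-1}+\sum_{D\in\cB}D$ is big. By (1), there are $D_1',\dots,D_q'\in\cB$ with $1\leq q\leq n$ such that $F_{n-1}+D_1'+\dots+D_q'$ is big. Lemma~\ref{lem key} then contradicts our assumption. Hence $\cN(F_{n-1},\cB)$ is the full simplex on $\cB$, and \eqref{eq claim} holds.

\medskip

{\bf Case 2.} $j<n-1$.

Choose $D_{j+1}\in\cB$ maximizing $\tau(\,\cdot\,,F_j)$. Put
\[
\cB'=\cB\setminus\{D_{j+1}\},\qquad \cB''=\{D\in\cB'\mid F_{j+1}+D\text{ is not big}\}.
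\]
Deleting the vertex $D_{j+1}$ gives $\cN(F_j,\cB')$, and the link of this vertex is $\cN(F_{j+1},\cB'')$. Both come from admissible data. The exact sequence
\[
\tH_i(\cN(F_j,\cB'))\to\tH_i(\cN(F_j,\cB))\to\tH_{i-1}(\cN(F_{j+1},\cB''))
\]
and the two inductive hypotheses prove \eqref{eq claim}.
\end{proof}

\subsection{Proof of main theorems}

\begin{proof}[Proof of Theorem~\ref{thm main}]
By Proposition~\ref{prop leray}(2), $X$ carries a big reduced divisor $H$ with $\eps(H)<\Lambda$. By Proposition~\ref{prop descent}, it carries a big Weil divisor of volume at most $(6n\Lambda)^n$. Lemma~\ref{lem bdd} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm helly}]
Among the components of the given divisors, choose a minimal set $\cA$ with big sum. Any $n$ components lie in the union of $n$ of the given divisors, so $|\cA|\geq n+1$. The complex $\cN(\cA)$ is the boundary of a simplex, hence a sphere of dimension $|\cA|-2\geq n-1$. Apply Theorem~\ref{thm main}.
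\end{proof}

For the remaining statements we identify rays in the pseudo-effective cone with classes of degree one with respect to a fixed ample divisor. The boundary rays then form a sphere $\mathbb{S}$ of dimension $\rho-2$. For a finite set $\cA$ of prime divisors, let $P_\cA$ be the polytope of rays in the cone spanned by $\cA$. Put $E_\cA=P_\cA\cap\mathbb{S}$, which is a union of faces of $P_\cA$.

Consider the natural affine map from the full simplex on $\cA$ onto $P_\cA$. The preimage of $E_\cA$ is $|\cN(\cA)|$, because bigness of an effective divisor depends only on its support. The fibers are convex, so the Vietoris--Begle theorem gives
\begin{equation}\label{eq nerve}
\tH_*(\cN(\cA),\bZ)\simeq\tH_*(E_\cA,\bZ).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor boundary}]
We have $W=\mathbb{S}\setminus E_\cA$. By Alexander duality, $\tH_k(W,\bQ)\simeq\tH^{\rho-3-k}(E_\cA,\bQ)$. Since $X\notin\mathcal{P}_n$, this vanishes for $\rho-3-k\geq n-1$ by \eqref{eq nerve}.
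\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm group}]
The group $\Gamma_X$ preserves a lattice, so it has a torsion-free subgroup $\Gamma$ of finite index. Conditions (2) and (3) pass to $\Gamma$.

We use Looijenga's results on cones of polyhedral type \cite[Theorem~3.8, Proposition~4.1, Application~4.14]{Loo14}. By (2), they give the following.
\begin{itemize}
\item The effective cone of $X$ is the convex hull of the rational pseudo-effective classes.
\item It has a $\Gamma$-invariant decomposition into rational polyhedral cones, closed under taking faces and with finitely many orbits.
\item Every rational polyhedral subcone is covered by finitely many members of this decomposition.
\end{itemize}
Let $\cT$ be the associated polyhedral complex of rays, and let $\cT_\infty$ be the subcomplex of cells containing no big class.

Every finite subcomplex of $\cT$ lies in some $P_\cA$, and every $P_\cA$ lies in a finite subcomplex of $\cT$. The same holds for $\cT_\infty$ and the sets $E_\cA$. Hence $\cT$ is acyclic, and \eqref{eq nerve} gives
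\begin{equation}\label{eq limit}
\tH_*(\cT_\infty,\bZ)\simeq\varinjlim_\cA\tH_*(\cN(\cA),\bZ).
\end{equation}

The cells outside $\cT_\infty$ give a locally finite decomposition of the set of big rays. This set is an open ball of dimension $\rho-1$, on which $\Gamma$ acts freely and properly. To each such cell of dimension $j$ there corresponds a dual cell of dimension $\rho-1-j$ in the barycentric subdivision. The dual cells form a complex $\mathcal{D}$, which is an equivariant deformation retract of the ball and is finite modulo $\Gamma$. Thus $\mathcal{D}/\Gamma$ is a finite classifying space for $\Gamma$.

The compactly supported cellular cochain complex of $\mathcal{D}$ is the chain complex of the pair $(\cT,\cT_\infty)$ with reversed degrees. By \cite[VIII.7.5]{Bro82},
\[
H^k(\Gamma,\bZ\Gamma)\simeq H^k_c(\mathcal{D},\bZ)\simeq H_{\rho-1-k}(\cT,\cT_\infty;\bZ)\simeq\tH_{\rho-2-k}(\cT_\infty,\bZ).
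\]
If this is non-zero for some $k<\rho-n$, then $\rho-2-k\geq n-1$, and $X\in\mathcal{P}_n$ by \eqref{eq limit}.

For the last assertion, $\Gamma$ has a finite classifying space, so $H^k(\Gamma,\bZ\Gamma)\neq0$ for $k=\operatorname{cd}\Gamma$ \cite[VIII.6.7]{Bro82}. If $\Gamma$ is not one-ended, then $H^k(\Gamma,\bZ\Gamma)\neq0$ for $k=0$ or $k=1$.
\end{proof}

\begin{rem}\label{rem sharp}
(1) For $n=2$, the number $n+1$ in Theorem~\ref{thm helly} cannot be lowered, and hence neither can the degree $n-1$ in Theorem~\ref{thm main}. For $d\geq3$, take a K3 surface whose Picard lattice is spanned by two $(-2)$-curves with intersection number $d$. Neither curve is big, and their sum is big. Every ample divisor has square at least $2(d-2)$, so these surfaces are unbounded.

(2) Stability cannot be dropped. Let $S$ be a K3 surface containing ten $(-2)$-curves with dual graph $T_{2,3,7}$; they form a minimal set with big sum. Let $S_d$ be a K3 surface of Picard number one and degree $2d$. Together with an ample curve on $S_d$, the ten curves give a minimal set of eleven prime divisors with big sum on the fourfold $S\times S_d$. The least volume of a big divisor on $S\times S_d$ tends to infinity with $d$, so these fourfolds are not bounded modulo flops.
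\end{rem}

\end{document}
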